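\documentclass[10pt]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\kk}{\mathfrak k}
\newcommand{\m}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\wG}{\widetilde G}

\begin{document}

\title[Quadratic twists of degree four $L$--functions]{The first moment of quadratic twists of symplectic $L$--functions of degree four over number fields}
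\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal representation of $\GL_4$ of symplectic type over a number field. We show that the sum of $L(\frac12,\pi\otimes\chi)$ over the quadratic characters of conductor up to $X$ is $O(X^{7/6+\epsilon})$. The quadratic large sieve gives the exponent $3/2$, and the Lindel\"of hypothesis predicts $1$. We also go beyond the large sieve for a class of $L$--functions of degree eight over $\Q$. The results are unconditional.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the quadratic twists of an $L$--function of degree four which does not factor. Let $F$ be a number field. A cuspidal representation $\pi$ of $\GL_4(\A_F)$ is of \emph{symplectic type} if $L(s,\pi,\wedge^2)$ has a pole at $s=1$. In that case $L(\frac12,\pi\otimes\chi)\ge0$ for every quadratic Hecke character $\chi$, by Lapid and Rallis \cite{LR}. Write $N\chi$ for the norm of the conductor of $\chi$. Our main result is the following.

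\begin{theorem}\label{main}
Let $\pi$ be a cuspidal representation of $\GL_4(\A_F)$ of symplectic type. For every $\epsilon>0$,
\begin{equation}\label{moment}
\sum_{\substack{\chi^2=1\\ N\chi\le X}}L(\tfrac12,\pi\otimes\chi)\ll_{F,\pi,\epsilon}X^{7/6+\epsilon}.
\end{equation}
\end{theorem}

The theorem applies to symmetric cubes of cusp forms on $\mathrm{PGL}_2$ \cite{KimSh} and to spinor $L$--functions of generic cusp forms on $\mathrm{PGSp}_4$ \cite{CKPSS}, whenever the transfer to $\GL_4$ is cuspidal. By positivity we may also restrict \eqref{moment} to characters coming from $\Q$.

\begin{corollary}\label{eight}
Let $F$ be a quadratic field and let $\pi$ be as above. As $d$ runs over fundamental discriminants,
$$\sum_{|d|\le X}L\big(\tfrac12,\pi\otimes(\chi_d\circ N_{F/\Q})\big)\ll X^{7/3+\epsilon}.$$
\end{corollary}

Indeed, $\chi_d\circ N_{F/\Q}$ has conductor of norm $O(d^2)$ and determines $d$ up to two choices. These are $L$--functions of degree eight over $\Q$, for which the large sieve gives $X^{5/2+\epsilon}$.

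Four is the degree at which the known methods for quadratic twists reach their limit. In degree at most three there are asymptotic formulas with a power saving, due among others to Soundararajan \cite{Sound}, Diaconu, Goldfeld and Hoffstein \cite{DGH}, and Bump, Friedberg and Hoffstein \cite{BFH04}. In degree four, Soundararajan and Young \cite{SY} evaluated the second moment of the twists of a modular form under GRH, and Florea \cite{Florea} found the three leading terms in the fourth moment of quadratic Dirichlet $L$--functions over $\mathbb F_q[x]$. Li \cite{Li} removed GRH from the first result, and Shen and Stucky \cite{SS} proved the analogue of the second over $\Q$. Over function fields much more is now known. A weighted fourth moment has an exact formula \cite{DPP}, and each moment has been evaluated when $q$ is large in terms of its order \cite{BDPW,MPPRW}.

The unconditional results in degree four just mentioned over $\Q$, as well as Heath-Brown's bound $X^{1+\epsilon}$ for the fourth moment \cite{HB}, rely on a factorization of the $L$--function into two pieces of degree two. Each piece is a Dirichlet polynomial of length $X$, where the quadratic large sieve is sharp. When $\pi$ is cuspidal, the approximate functional equation gives a single polynomial of length $X^2$. The large sieve \cite{HB,GL} and Cauchy--Schwarz then bound the sum in \eqref{moment} by $X^{3/2+\epsilon}$. We are not aware of a published improvement of this bound.

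Theorem \ref{main} removes two thirds of the gap between the large sieve and the Lindel\"of hypothesis. It falls short of the main goal in degree four, which is an asymptotic formula with a power saving. In particular it gives nothing new for the fourth moment of quadratic Dirichlet $L$--functions.

The proof makes no use of Dirichlet polynomials. By a formula of Lapid and Mao \cite{LM2,LM3}, the central values are squares of Whittaker coefficients of finitely many cusp forms on the metaplectic cover of $\Sp_4$. We study these through the Rankin--Selberg integral of Kohnen and Skoruppa \cite{KS}, applied to paramodular oldforms as in \cite{RS}. The device of viewing a fixed form at a large level and averaging over the level is due to Iwaniec \cite{Iw}.

\section{Background and tools}
\subsection{The metaplectic group}
Let $r=[F:\Q]$, let $\A=\A_F$, and let $\psi$ be the standard character of $F\backslash\A$. Fix a finite set $S$ of places which contains the archimedean places, the places above $2$, those where $F$ or $\pi$ is ramified, and all places of small norm. We take $S$ so large that $\OO_S$ is a principal ideal domain. The letters $\p,\q$ denote primes of $\OO_S$, and $\kk,\m$ denote ideals. Their norms are $p,q,k,m$. When $\p$ is understood, $\OO$ is the completed local ring and $\varpi\in\OO_S$ is a generator of $\p$. The symbol $\E$ denotes an average. Implied constants never depend on the primes outside $S$.

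Let $V=V_1\oplus V_2$ be a symplectic space with form $\omega$, where $V_i$ has a basis $e_i,f_i$ with $\omega(e_i,f_i)=1$. Put $G=\Sp(V)$ and $H_i=\Sp(V_i)$. For $x\in V$, $y\in V_1$ and $w\in V_2$ we have the unipotent elements
$$u_x(t):v\mapsto v+t\omega(x,v)x,\qquad E(y,w):v\mapsto v+\omega(y,v)w+\omega(w,v)y.$$
The stabilizer of $e_1$ is the Jacobi group $J=H_2\ltimes U$. Here $U$ is a Heisenberg group, whose center $Z$ consists of the elements $z(t)=u_{e_1}(t)$. Let $N\subset J$ be the maximal unipotent subgroup fixing the flag $\langle e_1\rangle\subset\langle e_1,e_2\rangle$. We write $[G]=G(F)\backslash G(\A)$, and likewise for subgroups. All these quotients have volume one.

For $\p\notin S$, let $\Lambda=\Lambda_1\oplus\Lambda_2$ be the standard lattice in $V(F_\p)$ and let $K=K_\p=\Sp(\Lambda)$. We also write $\one_\Lambda$ for the product of the characteristic functions of these lattices over all $\p\notin S$. An element $h\in G(F_\p)$ has \emph{type} $(j_1,j_2)$, with $j_1\ge j_2\ge0$, if its elementary divisors are $\varpi^{\pm j_1},\varpi^{\pm j_2}$. For bounded $j_1$, the Harish-Chandra function satisfies $\Xi(h)\ll p^{-2j_1-j_2}$.

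Let $\wG$ be the metaplectic double cover. It splits over $G(F)$ and over each $K_\p$. Unipotent elements have canonical lifts, which are compatible with conjugation and with these splittings. Functions on $\wG$ are genuine, and $hf$ denotes the right translate of $f$ by $h$.

We call an irreducible cuspidal representation $\sigma$ of $\wG(\A)$ \emph{good} if, for every $\p\notin S$, the component $\sigma_\p$ is an irreducible unramified principal series whose Satake parameters satisfy
\begin{equation}\label{JS}
p^{-1/2}<|\alpha_1|,|\alpha_2|<p^{1/2}.
\end{equation}
The letter $\varphi$ always denotes a smooth unit vector in a good representation, fixed by $K_\p$ for all $\p\notin S$. It is bounded, and so are its derivatives.

\subsection{Preliminary lemmas}
The map $g\mapsto x=g^{-1}e_1$ identifies $J(\A)\backslash G(\A)$ with a subset of full measure in $V(\A)$, and it carries the quotient measure to the self-dual measure. For a function $f$ on $J(F)\backslash\wG(\A)$, put
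$$f_Z(g)=\int_{[Z]}f(zg)\,dz,\qquad \rho_f(x)=\int_{[J]}|f(jg)|^2\,dj,\qquad \rho^0_f=\rho_{f_Z}.$$
Then $\rho^0_f\le\rho_f$ and $\rho_{hf}(x)=\rho_f(h^{-1}x)$, and the same rule holds for $\rho^0_f$. If $f$ is left invariant under $G(F)$, then $\rho_f$ and $\rho_f^0$ are invariant under scaling by $F^\times$.

Let $\Phi$ be a self-dual function on $V(F_S)$ which is a Gaussian at each archimedean place and the characteristic function of a lattice containing $e_1$ at each finite place. We identify $t>0$ with the element of $F_S^\times$ which is $t^{1/r}$ at the archimedean places and $1$ elsewhere. Let $C$ be a relatively compact fundamental domain for $\OO_S^\times$ in the norm one subgroup of $F_S^\times$, and define
$$\Phi_X(x_S)=\E_{c\in C}\,\Phi(cX^{-1/2}x_S),\qquad I_X(\rho,\Psi)=\int_{V(\A)}\rho(x)\Phi_X(x_S)\Psi(x^S)\,dx.$$
The function $\Phi_X$ increases with $X$ and has integral $X^2$. Our functions $\Psi$ are invariant under scaling by local units. So if $\rho$ is $F^\times$-invariant, then $I_X$ does not depend on $C$, and
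\begin{equation}\label{scale}
I_X\big(\rho,\Psi(b^{-1}\,\cdot\,)\big)=I_{X/|b|_S^2}(\rho,\Psi)\qquad(b\in F^\times).
\end{equation}
The central quantity of the paper is
$$\cA(X)=\cA_\varphi(X)=I_X(\rho^0_\varphi,\one_\Lambda).$$
It increases with $X$ and is $O(X^2)$. Since cusp forms decay rapidly, $\cA(X)\ll_A X^A$ for $X\le1$.

\begin{lemma}\label{poisson}
For a bounded function $f$ on $G(F)\backslash\wG(\A)$,
$$\|f\|^2\Psi(0)+I_X(\rho_f,\Psi)=X^2\big(\|f\|^2\widehat\Psi(0)+I_{1/X}(\rho_f,\widehat\Psi)\big).$$
\end{lemma}
\begin{proof}
By unfolding, the left side is $\int_{[G]}|f(g)|^2\sum_{v\in V(F)}(\Phi_X\Psi)(g^{-1}v)\,dg$. Apply Poisson summation to the sum over $v$, and note that $C^{-1}$ is again a fundamental domain.
\end{proof}

\begin{lemma}\label{isolate}
Let $f$ be a combination of translates of $\varphi$ by elements of $\wG(\A^S)$, with coefficients of total absolute value at most one. Suppose that $x_S$ lies in the support of $\Phi_X$, and that $t\mapsto f(z(t)g)$ is invariant under $\prod_{\p\notin S}\m^{-1}\OO_\p$. Then for every large $A$,
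$$f(g)-f_Z(g)\ll_A\big(\|x_\infty\|^2m^{-1/r}\big)^A.$$
In particular, if $X\le m$, replacing $|f|^2$ by $|f_Z|^2$ in an integral against $\Phi_X\one_\Lambda$ over such $g$ costs $O_A(X^2(X/m)^A)$.
\end{lemma}
\begin{proof}
We have $z(t)g=gu_x(t)$. The finite components of $x_S$ are bounded, so the Fourier series of $t\mapsto f(z(t)g)$ is supported on a fractional ideal of norm $\gg m$. Every nonzero element of this ideal has size $\gg m^{1/r}$ at some archimedean place. The derivatives of order $A$ in $t_\infty$ are $O_A(\|x_\infty\|^{2A})$, and integration by parts finishes the proof.
\end{proof}

\subsection{Upper bounds on matrix coefficients}
Let $\mathcal V\subset L^2(J(F)\backslash\widetilde J(\A))$ be the orthogonal complement of the $U(\A)$-invariant functions and of the theta functions of all nonzero indices. Let $\cH_Y$ be the space of functions $\xi$ on $J(F)\backslash\wG(\A)$ such that $j\mapsto\xi(jg)$ lies in $\mathcal V$ for almost all $g$, and
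$$\|\xi\|_Y^2=Y^{-2}\int\rho_\xi(x)\Phi_Y(x_S)\,dx<\infty.$$
The group $\wG(\A^S)$ acts unitarily on $\cH_Y$. The space is also stable under multiplication by bounded functions of $x$.

\begin{theorem}\label{tempered}
The function $\xi_0(g)=\varphi(g)\one_\Lambda(x^S)$ lies in $\cH_Y$. If $\xi\in\cH_Y$ is fixed by $K_\p$, and $h\in\wG(F_\p)$ has type $(j,0)$ with $j\le2$, then
$$\langle h\xi,\xi\rangle_Y\ll p^{-2j}\|\xi\|_Y^2.$$
\end{theorem}
The proof is given in Section \ref{sectemp}.

\subsection{Outline of the proof}
The moment in \eqref{moment} is bounded by $\cA(X)$, which is the mass of the Fourier--Jacobi coefficient of index zero. At this scale there are about $X$ indices, with total mass $X^2$, so we need to show that the index zero does not take much more than its share.

Raising the level by $\kk^2$ keeps only the indices divisible by $\kk^2$. The modulus has to be a square because of the metaplectic cover. Poisson summation turns the remaining mass into a matrix coefficient of a product of commuting operators $\cS_\p$, one for each $\p\mid\kk$, at the dual scale $Y=k^4/X$. Bounding these operators gives the exponent $4/3$.

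To go further we take $\kk=\p\p'\q$ and average over $\p$ and $\p'$. This produces a square, from which $\cS_\q$ can be removed by positivity. We open the square and use Poisson summation in the opposite direction. The off-diagonal terms are then controlled by $\cA$ at the scale $X^{2/3}$, and iterating leads to the exponent $7/6$.

\section{Setup of the problem}
We will prove the following bound, which implies Theorem \ref{main} by the lemma after it.

\begin{theorem}\label{Abound}
For $X\ge1$ we have $\cA_\varphi(X)\ll_{\varphi,\epsilon}X^{7/6+\epsilon}$.
\end{theorem}

\begin{lemma}\label{reduce}
There are finitely many $\varphi$, depending only on $\pi$, such that the sum in \eqref{moment} is $O\big(X^\epsilon\sum_\varphi\cA_\varphi(X)\big)$.
\end{lemma}
\begin{proof}
Write $\chi=\chi_d$ with $d\in\OO_S$ square-free, so that $|d|_S\le N\chi$. We may assume that $L(\frac12,\pi\otimes\chi_d)\ne0$. Let $\psi_d(u)=\psi(u_{12}-du_{23}/2)$, where $u_{12}$ and $u_{23}$ are the short and long simple root coordinates of $u\in N$. Let $W_d(\varphi,g)$ be the corresponding Whittaker function.

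Let $\sigma_d$ be the descent \cite{GRS} of $\pi\otimes\chi_d$ with respect to $\psi(d\,\cdot)$. It is an irreducible cuspidal representation of $\wG(\A)$. Let $S'$ consist of $S$ and the primes dividing $d$. After conjugation by a rational torus element, the formula of Lapid and Mao (\cite[Theorem 6.2]{LM2}, \cite[Theorem 1.3]{LM3}) states that for $\varphi\in\sigma_d$ unramified outside $S'$,
\begin{equation}\label{LM}
|W_d(\varphi,1)|^2=\frac{\zeta_F^{S'}(2)\zeta_F^{S'}(4)}{2\prod_{v\in S'}c_v}\,\frac{L^{S'}(\frac12,\pi\otimes\chi_d)}{L^{S'}(1,\pi,\mathrm{Sym}^2)}\int^{\mathrm{st}}_{N(F_{S'})}\langle u\varphi,\varphi\rangle\overline{\psi_d(u)}\,du.
\end{equation}
The integral is regularized as in \cite{LM1}, and $N(\OO_{S'})$ has covolume one. The constant $c_v$ is nonzero and depends only on $(\pi\otimes\chi_d)_v$. It is $\pm1$ for finite $v$.

We first show that the $\sigma_d$ fall into finitely many isomorphism classes. The theta lift of $\sigma_d$ to $\mathrm{SO}_5$ is the generic cuspidal representation which transfers to $\pi\otimes\chi_d$ (see \cite[\S1]{LM3}), and this transfer is compatible with the local one at every place \cite{JS}. By Howe duality, there are finitely many possibilities for $\sigma_{d,v}$ when $v\in S$.

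For $\p\notin S$, Kudla's theorem \cite{Kudla} shows that $\sigma_{d,\p}$ is a constituent of a principal series. Replacing $\psi$ by $\psi(d\,\cdot)$ multiplies the Weil factor by $\chi_d$, which cancels the twist of $\pi$. So this principal series is unramified and independent of $d$, with the same exponents as $\pi_\p$. By \cite{LRS},
\begin{equation}\label{LRS}
|\alpha_i|^{\pm1}\le p^{1/2-1/17},
\end{equation}
so it is irreducible \cite{Zorn}. This proves the claim, and shows that each $\sigma_d$ is good.

Cuspidal multiplicities are finite. Hence a unit vector of $\sigma_d$ is a linear combination, with bounded coefficients, of the corresponding vectors in finitely many fixed copies of $\sigma_d$. We may therefore fix the isomorphism class of $\sigma_d$, and assume that $d=d_0s^2$ with $d_0\in F_S^\times$ fixed and $s\in F_S^\times$. After multiplying $d$ by the square of an $S$-unit, we have $s_v\ll X^{1/2r}$ at the archimedean places, and $cs$ is integral at the finite places of $S$ for every $c\in C$.

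Let $t\in\wG(F_S)$ act by $s^{-1}$ on $e_1,e_2$ and by $s$ on $f_1,f_2$. Then $\psi_d(tut^{-1})=\psi_{d_0}(u)$. Choose a vector, unramified outside $S$, whose regularized integral over $N(F_S)$ against $\psi_{d_0}$ is nonzero. It exists by \eqref{LM}, since $\sigma_d$ is generic. By \eqref{LRS} and Lemma \ref{ramified} in the Appendix, each prime dividing $d$ changes \eqref{LM} by a factor $\asymp1$. So for $g$ in a fixed small neighborhood $D$ of $1$ in $\wG(F_S)$,
$$\sum_\varphi|W_d(\varphi,tg)|^2\gg X^{-\epsilon}\delta(t)L(\tfrac12,\pi\otimes\chi_d),$$
where $\varphi$ runs over the fixed copies of our vector and $\delta$ is the modulus character.

The $U$-constant term of $\varphi$ vanishes, and $H_2(F)$ is transitive on the nontrivial characters of $[U/Z]$. Two applications of Parseval's identity therefore give
$$\cA_\varphi(X)=\sum_{d\in F}\int_{N(\A)\backslash G(\A)}|W_d(\varphi,g)|^2\,\Phi_X(x_S)\one_\Lambda(x^S)\,dg.$$
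The image of $tD\prod_\p K_\p$ in $N(\A)\backslash G(\A)$ has measure $\gg\delta(t)^{-1}$, and $\Phi_X\one_\Lambda\gg1$ on it. The lemma follows.
\end{proof}

We now raise the level. Fix $\p$, and define $a\in H_1(F_\p)$ by $ae_1=\varpi^{-1}e_1$ and $af_1=\varpi f_1$. Put
$$L_1=\varpi a\Lambda_1=\OO e_1+\p^2f_1,\qquad L=L_1\oplus\varpi^2\Lambda_2,\qquad L'=L_1\oplus\Lambda_2.$$
The lattice $L$ has index $p^6$ in $\Lambda$, and its dual is $\varpi^{-2}L'$. Let $L^\times=L\setminus\varpi^2a\Lambda$ be the set of vectors in $L$ whose first component is primitive in $L_1$.

The group $K'=a\Sp(\Lambda_1)a^{-1}$ preserves $L$ and $L'$. We lift it to $\wG$ by conjugating the lift of $\Sp(\Lambda_1)$. The lifts of $K$ and $K'$ agree on $K\cap K'$, because this group is generated by unipotent and diagonal elements, and the cover of the diagonal torus is abelian.

There are $p^2+p$ cosets in $K'/(K\cap K')$. One is trivial, $p-1$ are represented by the elements $z(b/\varpi)$ of type $(1,0)$, and the remaining $p^2$ have type $(2,0)$. For the latter, the lattices $h\Lambda$ form the orbit of $a^2\Lambda$ under $K\cap K'$, and $\Lambda\cap h\Lambda=L'$.

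Let $R=R_\p$ be the average over $K'$.

\begin{lemma}\label{invariance}
Let $f$ be fixed by $K$.
\begin{enumerate}
\item Every $x\in L^\times$ has the form $he_1$ with $hRf=Rf$.
\item $Rf$ is fixed by every $\kappa\in K$ with $\kappa e_1\in\OO e_1+\varpi^2\Lambda$.
\item $Rf$ is fixed by $u_x(t)$ for all $x\in L$ and $t\in\p^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The vector $Rf$ is fixed by $K'$, and by $\Sp(\Lambda_2)$, which commutes with $K'$. It is also fixed by $E(y,w)$ for $y\in L_1$ and $w\in\Lambda_2$, since all $K'$-conjugates of this element lie in $K$. The elements $E(\varpi^2f_1,w)$ and $K'$ move $e_1$ to any point of $L^\times$, which gives (1). In the same way, (2) reduces to $\kappa\in J(\OO)$, and this group is generated by $\Sp(\Lambda_2)$, $z(\OO)$ and the $E(e_1,w)$. For $x\in L^\times$, part (3) follows from (1), since $z(\p^{-2})\subset K'$. For the other $x$ we have $K'x\subset\varpi\Lambda$, so all $K'$-conjugates of $u_x(t)$ lie in $K$.
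\end{proof}

For square-free $\kk$, let $\varphi_\kk=\prod_{\p\mid\kk}R_\p\,\varphi$ and $\mu_\kk=k^2\|\varphi_\kk\|^2$. Then $\mu_\kk=\prod_{\p\mid\kk}\mu_\p$. Let $\one_{L_\kk}$ and $\one_{L'_\kk}$ be obtained from $\one_\Lambda$ by using $L$ and $L'$ at the primes dividing $\kk$, and put
$$T(\kk,X)=k^2I_X(\rho_{\varphi_\kk},\one_{L_\kk})\ge0.$$

On $\cH_Y$, the operator $\Pi_\p=\one_{L'}(x_\p)R_\p$ is an orthogonal projection. With $R_K$ denoting the average over $K$, define
$$\cS_\p=p^4R_K\Pi_\p R_K,\qquad \cS_\kk=\prod_{\p\mid\kk}\cS_\p,\qquad M(\kk)=\langle\cS_\kk\xi_0,\xi_0\rangle_Y-\mu_\kk.$$
The $\cS_\p$ are commuting positive operators, and $\langle\cS_\kk\xi_0,\xi_0\rangle_Y=k^4Y^{-2}I_Y(\rho_{\varphi_\kk},\one_{L'_\kk})$. Lemma \ref{poisson} and \eqref{scale} now give the basic identity
\begin{equation}\label{identity}
T(\kk,X)=M(\kk)+\mu_\kk\frac{k^2}{Y^2},\qquad XY=k^4.
\end{equation}

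From here on we assume that, for some $0<\theta\le1$,
\begin{equation}\label{hyp}
\cA(X)\ll X^{1+\theta}\qquad(X>0).
\end{equation}
This holds for $\theta=1$.

\section{The contribution from index zero}
In this section we compare $T(\kk,X)$ with $\cA(X)$ in both directions.

Let $f$ be fixed by $K$, and fix the coordinates of $x$ away from $\p$. Then $\rho^0_f$ depends only on the valuation of $x_\p$. Let $r_i^2$ be its value when this valuation is $i$, so that
\begin{equation}\label{ri}
r_i^2\ll p^{4i}\int_{\varpi^i\Lambda}\rho^0_f\,dx_\p.
\end{equation}
Among the cosets $h\in K'/(K\cap K')$, there are $p^2$ represented by $z(\p^{-2})$, and $Z$ is central in $J$. For $p-1$ of the others, $h^{-1}e_1$ has valuation $1$, and for the last one it has valuation $2$. Hence at $x_\p=e_1$,
\begin{equation}\label{const}
(Rf)_Z=\frac p{p+1}f_Z+O\Big(\frac{r_1}p+\frac{r_2}{p^2}\Big),
\end{equation}
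where the error is measured in $L^2([J])$.

\begin{lemma}\label{lower}
Suppose that $\kk$ has at most three prime factors, each of norm at least $Q$. If $XY=k^4$, then
$$\cA(X)/X\ll Y\,T(\kk,X)+(X/Q^2)^\theta.$$
\end{lemma}
\begin{proof}
Restrict the integral defining $T$ to $x_\p\in L^\times$ for $\p\mid\kk$, a set of measure $\gg k^{-6}$. By Lemma \ref{invariance}(1), we may set these coordinates equal to $e_1$. So $T(\kk,X)\gg k^{-4}\|(\varphi_\kk)_Z\|_*^2$, where $\|\cdot\|_*$ is the $L^2$ norm over $[J]$ and over the remaining coordinates of $x$, with the weight $\Phi_X\one_\Lambda$.

Expand the coset sums as in \eqref{const} at each prime dividing $\kk$. By \eqref{ri} and \eqref{scale},
$$\|\varphi_Z\|_*^2\ll\|(\varphi_\kk)_Z\|_*^2+\sum_{\substack{\m\mid\kk^2\\ m>1}}m^2\cA(X/m^2).$$
Also $\cA(X)\le\|\varphi_Z\|_*^2+\sum_{\p\mid\kk}\cA(X/p^2)$. Both sums are $O(X(X/Q^2)^\theta)$ by \eqref{hyp}.
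\end{proof}

For the rest of the paper $\eta>0$ is small and fixed, and $P$ is large.

\begin{lemma}\label{upper}
Let $Y=P^{4+\eta}$. Suppose that $\kk$ has at most two prime factors, each of norm at most $2P$. Then $T(\kk,k^4/Y)\ll Y^{\theta-1}$.
\end{lemma}
\begin{proof}
Let $X=k^4/Y$. Then $X/k^2\ll P^{-\eta}$. By Lemma \ref{invariance}(3) and Lemma \ref{isolate} with $\m=\kk^2$, we may replace $\rho_{\varphi_\kk}$ by $\rho^0_{\varphi_\kk}$ at a cost of $O(P^{-A})$.

For any $K$-fixed $f$, we claim that
\begin{equation}\label{localupper}
\int_L\rho^0_{Rf}\,dx_\p\ll p^{-6}\int_\Lambda\rho^0_f\,dx_\p+p^{-4}\int_{\varpi\Lambda}\rho^0_f\,dx_\p+\int_{\varpi^2\Lambda}\rho^0_f\,dx_\p.
\end{equation}
By \eqref{const}, the set $L^\times$ contributes $O(p^{-6}(r_0^2+r_1^2/p^2+r_2^2/p^4))$, which is acceptable by \eqref{ri}. Its complement $\varpi^2a\Lambda$ is stable under $K'$, so by convexity we may replace $Rf$ by $f$ there. This set lies in $\varpi\Lambda$ and has measure $p^{-8}$. It therefore contributes at most $p^{-8}r_1^2$ plus the last term of \eqref{localupper}. This proves the claim.

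Apply \eqref{localupper} at each $\p\mid\kk$, and then use \eqref{scale}. Any term involving $\varpi^2\Lambda$ is $O(P^{-A})$, since $X/p^4=(k/p)^4/Y\ll P^{-\eta}$. The other terms give
$$k^{-4}\sum_{\m\mid\kk}m^2\cA(X/m^2)\ll X^\theta/Y\ll Y^{\theta-1}.\qedhere$$
\end{proof}

\section{Bounding the operators on the dual side}
All estimates in this section are uniform in $Y>0$, and we omit $Y$ from the norms.

\begin{lemma}\label{operator}
Let $\xi\in\cH_Y$ be fixed by $K_\p$ and supported on $x_\p\in\Lambda$. Let $\xi_i$, for $i=1,2$, be its restriction to $x_\p\in\varpi^i\Lambda$. Then
$$\langle\cS_\p\xi,\xi\rangle\ll\|\xi\|^2+p\|\xi_1\|^2+p^2\|\xi_2\|^2.$$
\end{lemma}
\begin{proof}
We have
$$\langle\cS_\p\xi,\xi\rangle=\frac{p^4}{p^2+p}\sum_{h\in K'/(K\cap K')}\langle\one_{L'}\,h\xi,\xi\rangle.$$
The lattice $L'$ has density $p^{-2}$ in $\Lambda$ and density $p^{-1}$ in $\varpi\Lambda$. So the trivial coset contributes $O(p^{-2}\|\xi\|^2+p^{-1}\|\xi_1\|^2+\|\xi_2\|^2)$ to the sum. If $h$ has type $(2,0)$, then $L'=\Lambda\cap h\Lambda$, so the factor $\one_{L'}$ may be omitted. By Theorem \ref{tempered}, each of these $p^2$ terms is $O(p^{-4}\|\xi\|^2)$.

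It remains to show that for $h=z(b/\varpi)$, with $b$ a unit,
\begin{equation}\label{middle}
\langle\one_{L'}\,h\xi,\xi\rangle\ll p^{-3}\|\xi\|^2+p^{-2}\|\xi_1\|^2.
\end{equation}
Since $L'\cap\varpi\Lambda=\varpi\Lambda\cap h\varpi\Lambda$, this set contributes $\langle h\xi_1,\xi_1\rangle\ll p^{-2}\|\xi_1\|^2$. The other vectors of $L'$ are primitive in both $\Lambda$ and $h\Lambda$.

For $x_\p$ primitive in both lattices, let $\beta(x_\p)$ be the integral defining $\langle h\xi,\xi\rangle$, taken over all variables except $x_\p$. By Cauchy--Schwarz, $\beta\ll\|\xi\|^2$. Write $x_\p=y+w$, with $y\in\Lambda_1\cap h\Lambda_1$ and $w\in\Lambda_2$.

The group $\Sp(\Lambda_2)$ and the elements $E(y',w')$, with $y'\in\Lambda_1\cap h\Lambda_1$ and $w'\in\Lambda_2$, fix both $\xi$ and $h\xi$. They act transitively on the vectors with $w$ primitive. So $\beta$ takes a constant value $\beta_0$ on this set, which has measure $\asymp p^{-1}$. The vectors with $w$ imprimitive have measure $O(p^{-3})$. Applying Theorem \ref{tempered} to $\xi-\xi_1$, we find that $\beta_0\ll p^{-1}\|\xi\|^2$.

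Inside $L'$, the same two sets have measures $O(p^{-2})$ and $O(p^{-4})$. This proves \eqref{middle}.
\end{proof}

\begin{corollary}\label{crude}
For distinct primes $\p,\p'$,
$$\langle\cS_\p\xi_0,\xi_0\rangle\ll1,\qquad\langle\cS_\p\cS_{\p'}\xi_0,\xi_0\rangle\ll1,\qquad\|\cS_\p\xi_0\|^2\ll p,\qquad\mu_\p\ll1.$$
\end{corollary}
\begin{proof}
The function $\xi_0$ is bounded, and $\varpi^i\Lambda$ has measure $p^{-4i}$. So the first bound follows from Lemma \ref{operator}. For the second, apply the lemma at $\p$ to $p'^2\Pi_{\p'}\xi_0$, and then apply it at $\p'$.

For the third, let $\xi$ be the restriction of $\cS_\p\xi_0$ to $x_\p\notin\varpi^2\Lambda$. By positivity,
$$\|\xi\|^2=\langle\cS_\p\xi_0,\xi\rangle\ll\langle\cS_\p\xi,\xi\rangle^{1/2}\ll p^{1/2}\|\xi\|.$$
On $\varpi^2\Lambda$ the pointwise bound $\cS_\p\xi_0\ll p^4$ suffices.

Finally, \eqref{identity} and $T\ge0$ give $\mu_\p(1-p^2/Y^2)\le\langle\cS_\p\xi_0,\xi_0\rangle$, and we take $Y=2p$.
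\end{proof}

We can already improve \eqref{hyp}. Take $\kk=\q$, $Y=q$ and $X=q^3$. Then $T(\q,X)\ll1$ by \eqref{identity}, and Lemma \ref{lower} with $\theta=1$ gives $\cA(X)\ll X^{4/3}$. Since $\cA$ is increasing, this holds for all $X$. \emph{We assume from now on that $\theta\le1/3$.}

\section{The diagonal terms}
\begin{lemma}\label{diagonal}
Let $Y=P^{4+\eta}$ and $P\le p\le2P$. Then $\|(\cS_\p-\mu_\p)\xi_0\|_Y^2\ll p^{-2}$.
\end{lemma}
\begin{proof}
For $y=\kappa e_1$ with $\kappa\in K$, put $f(g,y)=\varphi_\p(g\kappa)$, and put $f(g,y)=0$ for $y\in\varpi\Lambda$. By Lemma \ref{invariance}(2), this is a well-defined function of $y\in\Lambda/\varpi^2\Lambda$. It is invariant under scaling $y$ by units, and it is $O(1)$. On the support of $\one_\Lambda$ we have
$$\cS_\p\xi_0(g)=p^4\,\E_\kappa\,\one_{L'}(\kappa^{-1}x_\p)\varphi_\p(g\kappa)=p^2\sum_{b\in\OO/\p^2}\E_\kappa\,\varphi_\p(g\kappa)\,\psi\Big(\frac{b\,\omega(x_\p,\kappa e_1)}{\varpi^2}\Big).$$
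The term $b=0$ is $p^2R_K\varphi_\p=\mu_\p\varphi$, because $\sigma_\p$ has only one $K$-fixed line. Sorting the other terms by the order of $b$, we get $(\cS_\p-\mu_\p)\xi_0=D_1(g,x_\p)+D_2(g,x_\p)$, where
$$D_i(g,x)=c_i\sum_{y\in\Lambda/\varpi^i\Lambda}f^{(i)}(g,y)\,\psi\big(\omega(x,y)/\varpi^i\big),\qquad c_1\asymp p^{-1},\quad c_2\asymp p^{-4}.$$
Here $f^{(2)}=f$, and $f^{(1)}$ is the average of $f$ over residue classes modulo $\p$.

Write $\|D_i\|_Y^2$ as an integral over $[G]$ of a sum over the nonzero vectors of $V(F)$. We add the zero vector, which only increases the sum, and apply Poisson summation as in Lemma \ref{poisson}. This gives
\begin{equation}\label{Dpoisson}
\|D_i\|_Y^2\le\int_{[G]}\Delta_i(g,0)\,dg+\int_{J(F)\backslash G(\A)}\Delta_i(g,x_\p)\,\Phi_{X_i}(x_S)\one_\Lambda(x^S)\,dg,
\end{equation}
where $X_i=p^{2i}/Y$ and
$$\Delta_i(g,x)=c_i^2\sum_yf^{(i)}(g,y)\overline{f^{(i)}(g,y+x)}.$$

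First let $i=1$. Since $\Delta_1\ll p^2$, the second integral in \eqref{Dpoisson} is $O(p^2X_1^2)=O(p^{-2})$. The first is $O(p^2\|R_1\varphi_\p\|^2)$, where $R_1$ is the average over the stabilizer in $K$ of the line of $e_1$ modulo $\p$. This is $O(p^{-2})$ by Lemma \ref{klingen} in the Appendix.

Now let $i=2$. The first integral is $O(\|\varphi_\p\|^2)=O(p^{-2})$. Since $\Delta_2\ll1$, the set $x_\p\in\varpi\Lambda$ contributes $O(p^{-4})$ to the second. So suppose that $x_\p$ is primitive.

The value $\Delta_2(g,tx_\p)$ is the same for all units $t$. The sum of $\Delta_2(g,tx_\p)$ over $t\in\p/\p^2$ is a sum of squares, so including these $t$ can only increase the total. Hence
$$\Delta_2(g,x_\p)\le\frac1{p^2-p}\sum_{t\in\OO/\p^2}\Delta_2(g,tx_\p)\ll\E_y\big|\E_{t\in\OO}f(g,y+tx_\p)\big|^2.$$
For $s\in\OO$, right translation of $g$ by $u_{x_\p}(s)$ changes $y$ by a multiple of $x_\p$, so it fixes the inner average. Thus Lemma \ref{isolate} applies with $m=1$, and $X_2\ll P^{-\eta}$. We may therefore replace the inner average by its constant term along $Z$.

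By convexity, the primitive vectors then contribute at most $O(P^{-A})$ plus a constant times
$$I_{X_2}(\rho^0_{\varphi_\p},\one_\Lambda)\le\E_{h\in K'}\,I_{X_2}(\rho^0_\varphi,\one_{h\Lambda}).$$
If $h$ has type $(2,0)$, then $h\Lambda$ has density $p^{-8}$ in $\varpi^{-2}\Lambda$ and density $p^{-5}$ in $\varpi^{-1}\Lambda$. Type $(1,0)$ occurs with probability $O(1/p)$, and then $h\Lambda$ has density $p^{-4}$ in $\varpi^{-1}\Lambda$. By \eqref{scale} and \eqref{hyp}, the last expression is
$$\ll p^{-8}\cA(p^4X_2)+p^{-5}\cA(p^2X_2)+\cA(X_2)\ll p^{4\theta-4}+p^{2\theta-3}\ll p^{-2}.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{main}}
By Lemma \ref{reduce}, it is enough to prove Theorem \ref{Abound}. Put
$$Y=P^{4+\eta},\qquad Q=P^{1/2}.$$
Let $\cP$ and $\cQ$ be the sets of primes with norms in $[P,2P]$ and $[Q,2Q]$, and define
$$\xi=\E_{\p\in\cP}(\cS_\p-\mu_\p)\xi_0.$$
The function $\xi$ does not depend on $Y$. By \eqref{identity}, Lemma \ref{upper} and the bound $\mu_\p\ll1$,
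\begin{equation}\label{Msmall}
M(\kk)\ll Y^{\theta-1}
\end{equation}
whenever $\kk$ is a product of at most two distinct primes from $\cP\cup\cQ$.

If $\p,\p'$ are distinct and prime to $\kk$, then the multiplicativity of $\mu$ gives
\begin{multline}\label{expand}
\big\langle\cS_\kk(\cS_\p-\mu_\p)\xi_0,(\cS_{\p'}-\mu_{\p'})\xi_0\big\rangle_Y\\
=M(\kk\p\p')-\mu_\p M(\kk\p')-\mu_{\p'}M(\kk\p)+\mu_\p\mu_{\p'}M(\kk).
\end{multline}
We expand $\|\xi\|_Y^2$, using \eqref{expand} with $k=1$ and \eqref{Msmall} off the diagonal, and Lemma \ref{diagonal} on the diagonal. The result is
\begin{equation}\label{xinorm}
\|\xi\|_Y^2\ll Y^{\theta-1}+P^{-3}\log P.
\end{equation}
At an arbitrary scale $Y'$, Corollary \ref{crude} gives the weaker bound $\|\xi\|_{Y'}^2\ll\log P$.

Next we apply Lemma \ref{operator} to $\xi$ at each $\q\in\cQ$, and average over $\q$. The first term is bounded by \eqref{xinorm}. By \eqref{scale}, the third is
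$$q^{-6}\|\xi\|^2_{Y/q^4}\ll P^{-3}\log P.$$
For the second, the average of $q\,\one_{\q\Lambda}(x_\q)$ is $O(\log P)$ unless $x$ is imprimitive at more than $20$ primes of $\cQ$. This exceptional set has measure $O(Q^{-63})$, while $|\xi|^2\ll Q^{16}$ pointwise, so its contribution is $O(Q^{-46})$. Hence
\begin{equation}\label{key}
\E_{\q\in\cQ}\langle\cS_\q\xi,\xi\rangle_Y\ll(Y^{\theta-1}+P^{-3})(\log P)^2.
\end{equation}

Now expand the left side of \eqref{key}. The terms with $\p=\p'$ are nonnegative, and we discard them. By \eqref{expand} and \eqref{Msmall}, each remaining term is $M(\p\p'\q)+O(Y^{\theta-1})$. So there is a square-free $\kk=\p\p'\q$ for which $M(\kk)$ is at most a constant times the right side of \eqref{key}.

For this $\kk$ we have $k^2\asymp P^5$ and $X=k^4/Y\asymp P^{6-\eta}$. Lemma \ref{lower} and \eqref{identity} give
$$\frac{\cA(X)}X\ll\Big(Y^\theta+\frac Y{P^3}\Big)(\log P)^2+\frac{k^2}Y+\Big(\frac X{Q^2}\Big)^\theta\ll P^{2\eta}\big(P+P^{5\theta}\big).$$
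Here $P$ is an arbitrary large number, $\eta$ is arbitrarily small, and $\cA$ is increasing. Thus \eqref{hyp} holds with $\theta$ replaced by any number greater than $\max(1/6,5\theta/6)$. Starting from $\theta=1/3$, finitely many repetitions give $\theta=1/6+\epsilon$. This proves Theorem \ref{Abound}, and with it Theorem \ref{main}.\qed

\section{Upper bounds for matrix coefficients}\label{sectemp}
We now prove Theorem \ref{tempered}. For $n\in F^\times$, the part of $L^2(J(F)\backslash\widetilde J(\A))$ on which $Z$ acts by $\psi(n\,\cdot)$ is $\Omega_n\otimes L^2([H_2])$, where $\Omega_n$ is the Heisenberg--Weil representation. The theta functions correspond to the constants in the second factor. Therefore
$$\mathcal V=\mathcal V_0\oplus\bigoplus_{n\ne0}\Omega_n\otimes L^2_0([H_2]),$$
where $\mathcal V_0$ is a sum of representations induced from characters of $N(\A)$.

\begin{lemma}
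For every $g$, the function $j\mapsto\varphi(jg)$ lies in $\mathcal V$.
\end{lemma}
\begin{proof}
By cuspidality, it is orthogonal to the $U(\A)$-invariant functions. For the theta functions, it is enough to show that $\mathrm{Hom}_{\widetilde J(F_\p)}(\sigma_\p,\Omega_{n,\p})=0$ at one prime.

We filter the principal series $\sigma_\p$ by the four orbits of $J$ on the flag variety. On the two orbits where the Lagrangian contains $e_1$, the group $Z$ acts trivially, so they contribute nothing. The other two are represented by
$$\langle e_2\rangle\subset\langle e_2,f_1\rangle\qquad\text{and}\qquad\langle f_1\rangle\subset\langle e_2,f_1\rangle.$$
Both stabilizers contain the Borel subgroup of $H_2$ fixing $\langle e_2\rangle$. On the torus element $e_2\mapsto te_2$, their modulus characters are $|t|^3$ and $|t|^2$. The corresponding values of $\delta^{1/2}$ are $|t|^2$ and $|t|$.

In the Schr\"odinger model, the only functional invariant under the unipotent radical of this Borel subgroup is evaluation at $0$. The torus acts on it by a character of absolute value $|t|^{1/2}$. By Frobenius reciprocity, a nonzero homomorphism would force one of the inducing characters of $\sigma_\p$ to have absolute value $|t|^{1/2}$. This contradicts \eqref{JS}.
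\end{proof}

\begin{proof}[Proof of Theorem \ref{tempered}]
The first assertion follows from the lemma. For the second, it is enough to show that $\cH_Y$ is a tempered representation of $\wG(F_\p)$, since then $|\langle h\xi,\xi\rangle|\le\Xi(h)\|\xi\|^2$ by \cite[Theorem 2]{CHH}.

This representation is a multiple of the one induced from the restriction of $\mathcal V$ to $\widetilde J(F_\p)$. The summand coming from $\mathcal V_0$ is induced from an amenable subgroup, so it is tempered. For $n\ne0$ we use Herz's majorization principle.

Let $j=uh\in\widetilde J(F_\p)$, with $u\in U$ and $h\in\widetilde H_2$, and let $\|h\|$ be the largest absolute value of an entry of $h$. The matrix coefficients of Schwartz vectors in $\Omega_{n,\p}$ are $O(\|h\|^{-1/2})$, uniformly in $u$. To see this, reduce to diagonal $h$ by the Cartan decomposition, and bound the integral by an $L^\infty$ norm times an $L^1$ norm. The matrix coefficients of smooth vectors in $L^2_0([H_2])$ are also $O(\|h\|^{-1/2})$, by the known bounds towards the Ramanujan conjecture \cite{BB}.

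So, on a dense subspace of $\Omega_n\otimes L^2_0([H_2])$, the matrix coefficients are $O(\|h\|^{-1})$. In particular they are dominated by the spherical function of the representation $\tau$ of $J/U=H_2$ unitarily induced from the trivial character of a Borel subgroup.

Now induce to $\wG(F_\p)$, and consider smooth sections with small support modulo $\widetilde J$ and with values in this subspace. Their matrix coefficients are dominated by matrix coefficients of smooth vectors in $\mathrm{Ind}_J^G\tau$. That representation is induced from a solvable subgroup, so these coefficients lie in $L^{2+\epsilon}$ for every $\epsilon>0$. Such sections span a dense subspace, and temperedness follows from \cite[Theorem 1]{CHH}.
\end{proof}

\section{Appendix}
\subsection{The Whittaker integral at primes dividing $d$}
The following computation uses the method of Casselman and Shalika, which was carried out for the metaplectic group in \cite{BFH91}.

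\begin{lemma}\label{ramified}
Suppose that $d$ has valuation one at $\p$, and that $\sigma_\p$ is an irreducible unramified principal series satisfying \eqref{LRS}. Give $N(\OO)$ volume one. For a $K$-fixed unit vector $v$,
$$\Big|\int^{\mathrm{st}}_{N(F_\p)}\langle uv,v\rangle\overline{\psi_d(u)}\,du\Big|\asymp1.$$
\end{lemma}
\begin{proof}
By \cite[\S2]{LM1}, the integral is $1+O(1/p)$ times the product of the Jacquet integrals of the normalized spherical vectors of $\sigma_\p$ and of its dual. Let $W(\alpha_1,\alpha_2)$ be the first of these. We claim that it equals
$$W_0=\Big(1-\frac{\alpha_1}{\alpha_2p}\Big)\Big(1-\frac{\alpha_1\alpha_2}p\Big)\Big(1-\frac{\alpha_1^2}p\Big)\Big(1-\frac{\alpha_2^2}p\Big).$$
The lemma then follows from \eqref{LRS}.

The Jacquet integral is a polynomial in $\alpha_1/\alpha_2$ and $\alpha_2$. Its constant term comes from $N(\OO)$ and is $1$. The rank one integral for the short simple root is $1-\alpha_1/(\alpha_2p)$. For the long simple root, the shell of valuation $-1$ contributes a complete sum of a quadratic character, which vanishes. The shell of valuation $-2$ contributes $-\alpha_2^2/p$, and the later shells vanish.

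By uniqueness of Whittaker functionals \cite{Sz}, the ratio of the values of $W$ at two points exchanged by a simple reflection is the same as in rank one. So $W/W_0$ is invariant under the Weyl group. The longest element moves each zero divisor of $W_0$ to a divisor on which $W_0$ does not vanish identically, so $W/W_0$ has no poles. It is therefore a Weyl invariant polynomial in $\alpha_1/\alpha_2$ and $\alpha_2$ with constant term $1$, and so it equals $1$.
\end{proof}

\subsection{An average over the Klingen parahoric}
Let $K_1$ be the stabilizer in $K$ of the line of $e_1$ modulo $\p$, and let $R_1$ be the average over $K_1$.

\begin{lemma}\label{klingen}
We have $\|R_1\varphi_\p\|\ll p^{-2}$.
\end{lemma}
\begin{proof}
Write $\varphi_\p$ as an average over the $p^2+p$ cosets in $K'/(K\cap K')$. The trivial coset contributes $O(p^{-2})$.

Let $z^-$ be the root subgroup opposite to $z$, and let $w(t)$ and $h(t)=w(t)w(1)^{-1}$ be the usual Steinberg elements of $\widetilde H_1$. For a unit $b$,
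$$z(b/\varpi)=z^-(\varpi/b)\,w(b/\varpi)\,z^-(\varpi/b),\qquad h(b/\varpi)=(b,\varpi)\,h(1/\varpi)h(b),$$
where $(b,\varpi)$ is the Hilbert symbol. Hence $R_1z(b/\varpi)\varphi=(b,\varpi)R_1h(1/\varpi)\varphi$, and the cosets of type $(1,0)$ sum to zero.

For each coset $h$ of type $(2,0)$ we have $\|R_1h\varphi\|=\|R_1a^2\varphi\|$. So it remains to show that
\begin{equation}\label{last}
\E_{\kappa\in K_1}\big|\langle a^{-2}\kappa a^2\varphi,\varphi\rangle\big|\ll p^{-4}.
\end{equation}
Let $(j_1,j_2)$ be the type of $a^{-2}\kappa a^2$. The integral formula for the spherical function and \eqref{JS} show that the matrix coefficient is
$$\ll p^{(j_1+j_2)/2}p^{-2j_1-j_2}=p^{-j_1}p^{-(j_1+j_2)/2}.$$

Let $s\ge1$ be the valuation of $\omega(\kappa e_1,e_1)$. The event $s\ge i$ has probability $O(p^{1-i})$. The lattice $\Lambda^*=a^2\Lambda$ contains $\varpi^{-2}e_1$, so $j_1\ge4-s$. Thus $s=1$ contributes $O(p^{-9/2})$ to \eqref{last}, and $s=2$ contributes $O(p^{-4})$.

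Now let $s\ge3$. Outside an event of probability $O(p^{-4})$, the $V_2$-components of $\kappa e_1$ and of $\kappa^{-1}e_1$ both have valuation exactly one. Then $\kappa\Lambda^*$ contains $\varpi^{-2}\kappa e_1$, whose $V_2$-component is not integral. It also contains a vector $\kappa w$, with $w\in\Lambda_2$, whose $V_2$-component is integral and whose $f_1$-coordinate has valuation one. It follows that
$$p^{j_1+j_2}=[\Lambda^*+\kappa\Lambda^*:\Lambda^*]\ge p^2.$$
So the matrix coefficient is $O(p^{-2})$ on an event of probability $O(p^{-2})$. This proves \eqref{last}.
\end{proof}

\end{document}
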